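\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\B}{\{0,1\}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Bounded-Depth Frege Lower Bounds Without Restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove exponential lower bounds for bounded-depth Frege proofs by a method which uses neither random restrictions nor a switching lemma. We first obtain a proof complexity generator of arbitrary polynomial stretch. For every $C$ there is a linear map $G:\B^n\to\B^{n^C}$ in $\mathbf{NC}^0$ such that, for every $b$, any depth $d$ refutation of $G(x)=b$ has size $\exp(n^{\Omega_C(4^{-d})})$. We then show that bounded-depth Frege cannot efficiently prove strong circuit lower bounds. There is no function on $\nu$ bits for which it has a short proof that circuits of size $2^{\nu^{2/3}\log^2\nu}$ fail to compute it. Both results rest on a key lemma which constructs an approximate disjunction of exponentially many events, as the solution to a least squares problem, in a space that has low degree polynomials but need not have any points.
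\end{abstract}

\section{Introduction}
Korten \cite{Kor26} recently completed the program of proving $\mathrm{Parity}\notin\mathbf{AC}^0$ by a top-down argument. The purpose of that program, discussed in \cite{Kor26,KR26}, is to find techniques for bounded depth computation which continue to work where random restrictions cannot be applied. In this paper we give such a technique for bounded depth \emph{proofs}, and we use it to obtain new lower bounds.

Ajtai \cite{Ajt94} showed that the pigeonhole principle has no polynomial size bounded-depth Frege proofs. The bound was made exponential in \cite{PBI93,KPW95} and was extended to Tseitin formulas in \cite{UF96,Ben02,Has21}. These arguments assign almost all of the variables without falsifying an axiom, and then apply a switching lemma. They are therefore suited to formulas which are very nearly satisfiable. Two central families of formulas are not of this kind.

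The first comes from \emph{proof complexity generators} \cite{ABRW04,Kra01}. A map $G:\B^n\to\B^M$ with $M>n$ is hard for a proof system if, for every $b$, the system has no short refutation of $G(x)=b$. When $M\gg n$ and $b$ is typical, every $x$ violates about half of these equations. The second family expresses \emph{circuit lower bounds}. The formula $\mathrm{Circuit}_s(f)$ asserts that a given truth table $f$ is computed by a circuit with $s$ gates. We prove the following.

\begin{theorem}\label{thm:gen}
For every integer $C\geq2$ there are $q\in\mathbb N$ and $\gamma>0$ such that for all large $n$ there is a linear map $G:\F^n\to\F^{n^C}$, with each output depending on at most $q$ inputs, which has the following property. For every fixed $d$, if $n$ is large enough, then for every $b$ each depth $d$ Frege refutation of $G(x)=b$ has size at least $\exp(n^{\gamma4^{-d}})$.
\end{theorem}

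\begin{theorem}\label{thm:tt}
Fix $d$ and let $\nu$ be large enough. For every $f:\B^\nu\to\B$ and every $s\geq 2^{\nu^{2/3}\log^2\nu}$, each depth $d$ Frege refutation of $\mathrm{Circuit}_s(f)$ has size at least $2^{2^{\nu^{1/3}}}$.
\end{theorem}

For $s\leq2^\nu$ the formula in Theorem~\ref{thm:tt} has size $2^{O(\nu)}$, so the bound is more than quasipolynomial. In particular bounded-depth Frege cannot efficiently prove that any function needs circuits of size $2^{\epsilon\nu}$. Taking $b$ at random in Theorem~\ref{thm:gen} gives hard constant width CNFs in which every assignment falsifies a constant fraction of the clauses.

Results of these two types were known for resolution \cite{ABRW04,Raz04}, for $k$-DNF resolution and polynomial calculus \cite{Raz15}, and for sum-of-squares \cite{AR23}. For bounded-depth Frege the closest results we know are the following. Kraj\'\i\v{c}ek's gadget generator (see \cite{Kra25}) is hard, but it stretches its input only by a lower order term. Khaniki \cite{Kha22} proved hardness of Nisan--Wigderson generators built on certain $\mathbf{NP}\cap\mathbf{coNP}$ functions, in an encoding where each output is described by nondeterministic witnesses, and deduced the hardness of some formalizations of lower bounds against $(\mathbf{NP}\cap\mathbf{coNP})/\mathrm{poly}$. To our knowledge no $\mathbf{NC}^0$ generator was known to be hard even with stretch $2n$, and no bound like Theorem~\ref{thm:tt} was known for deterministic circuits.

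We leave two related problems open. Our systems of equations have arbitrary right hand sides but a structured hypergraph, so we do not obtain lower bounds for fully random CNFs (see \cite{Con26} for recent progress at depth 2). We also do not reach $s=\mathrm{poly}(\nu)$ in Theorem~\ref{thm:tt}.

\subsection{Proofs and Formulas:}
Fix a Frege system, that is, a finite set of sound rule schemes for formulas built from variables and constants using $\neg$ and binary $\vee$. The \emph{disjuncts} of a formula are its maximal subformulas which do not begin with $\vee$. Variables and constants have depth 0, negation does not change the depth, and a formula beginning with $\vee$ has depth one more than its deepest disjunct. A depth $d$ refutation of a CNF derives the constant $0$ from its clauses, using only lines of depth at most $d$. Its size is its total number of symbols. An equation over $\F$ in $k$ variables is written as $2^{k-1}$ clauses.

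The formula $\mathrm{Circuit}_s(f)$ describes $\nu$ inputs followed by $s$ binary gates. Each gate $g$ has variables $l_{g,h},r_{g,h}$ for $h<g$ which select its two predecessors, and variables $\tau_{g,a,a'}$ for $a,a'\in\B$ which give its truth table. For $\alpha\in\B^\nu$, the variable $y_{g,\alpha}$ gives the value of $g$ on $\alpha$. When $g$ is an input it is the constant $\alpha_g$. The clauses are $\bigvee_hl_{g,h}$ and $\bigvee_hr_{g,h}$, the clauses of width at most 6 expressing
\[
l_{g,h}\wedge r_{g,h'}\wedge(y_{h,\alpha}=a)\wedge(y_{h',\alpha}=a')\ \longrightarrow\ (y_{g,\alpha}=\tau_{g,a,a'}),
\]
and the unit clauses $y_{\nu+s,\alpha}=f(\alpha)$.

\subsection{What Takes the Place of the Restriction?}
We solve the hard formula in a structure which we call a \emph{twisted cube}. This looks like the space of low degree polynomials on a Boolean cube, except that the product of two monomials may carry a sign. It is a refinement of the pseudo-expectation of Grigoriev \cite{Gri01} and Schoenebeck \cite{Sch08}. The extra feature is that each bit of the cube can be flipped by an exact symmetry. Because of the signs, the bits cannot in general be assigned values.

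To each formula in a short refutation we attach an operator on this space, which behaves like multiplication by its truth value. The whole difficulty lies in doing this for a disjunction of exponentially many formulas. We define its operator by a quadratic minimization, in the spirit of the variational formula for the harmonic mean transform in \cite{Kor26}. We then need to know that each disjunct has few sensitive directions outside a very small set. This step plays the part of the mirror set lemma of \cite{Kor26}. Our argument is not itself top-down, since the operators are built from the variables upward.

Several ingredients have earlier counterparts. The two-factor case of our generator is the hypergraph product of Tillich and Z\'emor \cite{TZ14}, and chain complexes were used to obtain sum-of-squares lower bounds in \cite{DFHT21,HL22}. Conjugating an inverse by exponential weights is the method of Combes and Thomas \cite{CT73}. Measuring a polynomial against the norms of its derivatives is familiar from work on polynomial threshold functions \cite{Kan11,KM22}.

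\subsection{Notation:}
Logarithms are base 2. We identify subsets of a finite set with vectors over $\F$, so $A+B$ is the symmetric difference and $|\cdot|$ is the Hamming weight. For an affine form $f$ over $\F$, $|f|$ is the number of variables in it. Inner product spaces are real, and $\norm{\cdot}$ is the Euclidean norm or the operator norm. A \emph{contraction} is an operator of norm at most 1.

\subsection{Roadmap}
In Section~\ref{sec:formulas} we state a general lower bound for formulas which can be solved in a twisted cube, and we derive Theorems~\ref{thm:gen} and~\ref{thm:tt} from it. In Section~\ref{sec:eval} we reduce the general bound to the ``disjunction lemma,'' which is proved in Section~\ref{sec:or}. No earlier lower bound is used in the proofs.

\section{The Hard Formulas}\label{sec:formulas}
\subsection{Twisted Cubes}
\begin{definition}[Twisted Cube]
A twisted cube of degree $R$ over a finite set $\Omega$ consists of a family $\mathcal G\ni\emptyset$ of subsets of $\Omega$ of size at most $3R$, and a space with an orthonormal basis $(\chi_A)_{A\in\mathcal G}$. Whenever $A,B\in\mathcal G$ and $|A|+|B|\leq3R$, we have $A+B\in\mathcal G$ and a product $\chi_A\chi_B=\pm\chi_{A+B}$ is specified. The product is commutative, has identity $\one=\chi_\emptyset$, satisfies $\chi_A\chi_A=\one$, and is associative on triples of total size at most $3R$.
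\end{definition}

We call $\pm\chi_A$ a \emph{signed monomial} of degree $|A|$, and we extend the product bilinearly. In the next definition $[y]$ should be read as $(-1)^y$.

\begin{definition}[$T$-solution]
A $T$-solution of a CNF assigns to each variable $y$ a signed monomial $[y]$ of degree at most $T$. With $[\neg y]=-[y]$, each clause must contain literals $y_1,\dots,y_k$, with $k\leq T$, such that $\prod_i(\one+[y_i])=0$.
\end{definition}

\begin{theorem}\label{thm:main}
For each $d$ there is $\epsilon_d>0$ such that the following holds for all large integers $T$. Suppose that a CNF has a $T$-solution in a twisted cube of degree $R\geq T^{4^{d+3}}$ over a set of size $|\Omega|<2^T$. Then each depth $d$ Frege refutation of it has size at least $2^{\epsilon_dT}$.
\end{theorem}

We now describe the generator. Let $t\geq2$, and let $H$ be an $r\times L$ matrix over $\F$ with at most $\ell$ ones in each column. Call $H$ \emph{$\rho$-expanding} if $|Hy|\geq|y|$ whenever $|y|\leq\rho$. Let $V_j$ be the $t$-fold tensor product which has $\F^L$ in position $j$ and $\F^r$ in the other positions, and let $V=\bigoplus_jV_j$. Define
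\[
\partial:(\F^L)^{\otimes t}\to V,\qquad \partial c=(H^{(1)}c,\dots,H^{(t)}c),
\]
where $H^{(j)}$ applies $H$ in every position except $j$. The generator is the transpose of $\partial$. It has $tLr^{t-1}$ inputs, and for each $\alpha\in[L]^t$ it has an output $G_\alpha(x)=\ip{\partial e_\alpha}{x}$. Each output depends on at most $q:=t\ell^{t-1}$ inputs.

\begin{lemma}[Tensor Lemma]\label{lem:tensor}
Suppose that $H$ is $24R$-expanding and $t\ell q\leq R$. For every $b\in\F^{[L]^t}$ there is a twisted cube of degree $R$ with $|\Omega|=(t-1)r^t$, together with a signed monomial $[f]$ for each affine form with $t\ell|f|\leq R$, such that:
\begin{enumerate}
\item $[f]$ has degree at most $t\ell|f|$, and $[0]=\one$, $[1]=-\one$.
\item $[f+f']=[f][f']$ whenever $t\ell(|f|+|f'|)\leq R$.
\item $[G_\alpha+b_\alpha]=\one$ for every $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H_j:V_j\to(\F^r)^{\otimes t}$ apply $H$ in position $j$. For $a=(a_1,\dots,a_t)\in V$ put
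\[
\pi(a)=(H_ja_j+H_1a_1)_{j=2}^t,
\]
and let $\Omega$ be the set of coordinates of this vector. Then $\pi\partial=0$ and $|\pi(a)|\leq t\ell|a|$. Let $J_j(a)\subseteq[L]$ be the set of $j$th indices of the nonzero entries of $a_j$. The \emph{width} of $a$ is $\max_j|J_j(a)|$. It is subadditive and is at most $|a|$. We claim that for $a$ of width at most $24R$:
\begin{itemize}
\item[(a)] If $\pi(a)=0$, then $a=\partial c$ for some $c$ supported on $J_1(a)\times\dots\times J_t(a)$.
\item[(b)] There is $a'$ of width at most $2|\pi(a)|$ with $\pi(a')=\pi(a)$.
\end{itemize}
Write $J_j=J_j(a)$, $U_j=H(\F^{J_j})$ and $u_j=H_ja_j$. Note that $H$ is injective on $\F^{J_j}$.

In (a) all the $u_j$ are equal to one tensor $u$. For each $j$ its fibers in direction $j$ lie in $U_j$, so $u\in\bigotimes_jU_j$. Hence $u=H^{\otimes t}c$ with $c\in\bigotimes_j\F^{J_j}$. Now $H_j(a_j+H^{(j)}c)=0$, and injectivity gives $a_j=H^{(j)}c$.

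For (b), let $I_j\subseteq[r]$ be the set of $j$th indices of the nonzero entries of $\pi(a)$, so $|I_j|\leq|\pi(a)|$. Choose a basis of $\F^r$ which contains bases of both $U_j$ and $\F^{I_j}$. This gives a projection $p_j$ onto $\F^{I_j}$ with $p_j(U_j)\subseteq U_j$. The map $p=\bigotimes_jp_j$ fixes each $u_j+u_1$. The fibers of $pu_j$ in direction $j$ lie in $U_j\cap\F^{I_j}=H(Y_j)$, where $Y_j=\{y\in\F^{J_j}:Hy\in\F^{I_j}\}$. So $pu_j=H_ja_j'$ for some $a_j'$ whose fibers in direction $j$ lie in $Y_j$, and $\pi(a')=\pi(a)$. By expansion each $y\in Y_j$ has $|y|\leq|I_j|$. A random element of $Y_j$ has expected weight half the size of the union of the supports of $Y_j$. That union therefore has size at most $2|I_j|$, which proves (b).

For $a\in\ker\pi$ of width at most $12R$, define $\sigma(a)=\ip{b}{c}$ with $c$ as in (a). The map $H^{\otimes t}$, and hence $\partial$, is injective on tensors supported in a box with sides at most $24R$. So $\sigma$ is well defined, and $\sigma(a+a')=\sigma(a)+\sigma(a')$ whenever all three terms are defined. Also $\sigma(\partial e_\alpha)=b_\alpha$.

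Let $\mathcal G$ consist of the sets $\pi(a)$ of size at most $3R$ for which $a$ has width at most $24R$. Using (b), choose for each $A\in\mathcal G$ a preimage $\overline A$ of width at most $2|A|$. If $|A|+|B|\leq3R$, then $\overline A+\overline B$ shows that $A+B\in\mathcal G$. Define
\[
\chi_A\chi_B=(-1)^{\sigma(\overline A+\overline B+\overline{A+B})}\chi_{A+B},\qquad
[\ip ax+c_0]=(-1)^{c_0+\sigma(a+\overline{\pi(a)})}\chi_{\pi(a)}.
\]
By additivity of $\sigma$, both bracketings of $\chi_A\chi_B\chi_{B'}$ have the sign given by $\sigma(\overline A+\overline B+\overline{B'}+\overline{A+B+B'})$. Additivity also gives item 2. The remaining properties are immediate.
\end{proof}

\begin{corollary}\label{cor:subst}
Suppose that $H$ is $24R$-expanding, $T\geq t^2\ell^t$ and $R\geq2T^2$, and fix $b$. Suppose that each variable of a CNF is assigned an affine form in at most $q$ of the inputs $x$. Suppose also that each clause has at most $T$ literals, and an index $\alpha$, such that no $x$ with $G_\alpha(x)=b_\alpha$ falsifies all of these literals. Then the CNF has a $T$-solution in the twisted cube of Lemma~\ref{lem:tensor}.
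\end{corollary}
\begin{proof}
Replace each form $f$ by $[f]$, which has degree at most $t\ell q\leq T$. Let $f_1,\dots,f_k$ be the forms of the given literals of a clause. The system $f_1=\dots=f_k=G_\alpha+b_\alpha=0$ is inconsistent. So for some $I\subseteq[k]$, the sum $\sum_{i\in I}f_i$ is either $1$ or $1+G_\alpha+b_\alpha$. In both cases $\prod_{i\in I}[f_i]=-\one$. Multiplication by any $[f_i]$ fixes $\prod_{i\leq k}(\one+[f_i])$. This product therefore equals its own negative.
\end{proof}

\subsection{Generators and Circuit Lower Bounds}
A $\rho$-expanding matrix exists whenever
\begin{equation}\label{eq:expander}
\ell\geq2,\qquad r\geq\max\{2^{16},(\ell\rho)^2\},\qquad r^{\ell/16}\geq4L.
\end{equation}
To see this, let each column be a sum of $\ell$ independent random basis vectors. Consider the $\ell k$ draws made by a set of $k\leq\rho$ columns. If at most $\ell k/4$ of them repeat an earlier draw, then the sum of these columns has weight at least $\ell k/2\geq k$. The probability that this fails for some set of $k$ columns is at most $L^k2^{\ell k}(\ell k/r)^{\ell k/4}\leq(Lr^{-\ell/16})^k\leq4^{-k}$. These probabilities sum to less than 1.

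\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Take $t=2C$, $\ell=16(t+1)$, $r=\lfloor(n/t)^{1/(2t-1)}\rfloor$ and $L=r^t$. The generator has at most $n$ inputs, and for large $n$ it has $r^{t^2}\geq n^C$ outputs. Add unused inputs, discard the surplus outputs, and extend $b$ arbitrarily to the discarded ones. By \eqref{eq:expander} we may take $H$ to be $24R$-expanding with $R=\lfloor\sqrt r/(24\ell)\rfloor$. Put $T=\lfloor R^{4^{-d-3}}\rfloor$. Each clause of $G(x)=b$ has at most $q$ literals and follows from one equation. So Corollary~\ref{cor:subst} and Theorem~\ref{thm:main} give the lower bound $2^{\epsilon_dT}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tt}]
Take
\[
t=\lceil\nu^{1/3}\rceil,\quad L=2^{\lceil\nu/t\rceil},\quad \ell=\nu,\quad T=\nu^{2t},\quad R=T^{4^{d+3}},\quad r=(24\ell R)^2.
\]
Then \eqref{eq:expander} holds with $\rho=24R$. The number $n$ of inputs of $G$, and also $|\Omega|$, are at most $2^{O_d(\nu^{2/3}\log\nu)}$. Split $\alpha\in\B^\nu$ into $t$ blocks, so that it becomes an element of $[L]^t$. Put $b_\alpha=f(\alpha)$, and put $b=0$ at the unused indices.

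For an input $x_v$ of $G$, let $\mathrm{sel}_v(\alpha)$ indicate whether $x_v$ occurs in $G_\alpha$. This is an AND of $t$ functions, each depending on one block, so it has a circuit of size $O(tL\nu)$. Consider the circuit with input $\alpha$ which computes
\[
G_\alpha(x)=\bigoplus_v\bigl(\mathrm{sel}_v(\alpha)\wedge x_v\bigr)
\]
by a chain of XOR gates, where each $x_v$ is stored in a constant gate. It has $O(ntL\nu)\leq s$ gates, and we pad it to exactly $s$ by putting dummy gates first.

Assign the variables of $\mathrm{Circuit}_s(f)$ according to this circuit. The wiring variables are constants, and each $\tau$ variable is a constant or some $x_v$. Each $y_{g,\alpha}$ is a constant, some $x_v$, or a partial sum of $G_\alpha(x)$. Each wiring clause contains a literal which is constantly true. The clauses of width at most 6 hold for all $x$. The output clause for $\alpha$ is the equation $G_\alpha(x)=b_\alpha$. Corollary~\ref{cor:subst} and Theorem~\ref{thm:main} give the lower bound $2^{\epsilon_dT}\geq2^{2^{\nu^{1/3}}}$.
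\end{proof}

\section{The Lower Bound}\label{sec:eval}
Fix a twisted cube as in Theorem~\ref{thm:main}. From now on $T$ is large in terms of $d$ and the Frege system, and implied constants may depend on these two. Set
\[
c_0=1,\quad c_{i+1}=4c_i+11,\quad \lambda_i=T^{-c_i},\quad \lambda_*=\lambda_{d+1},\quad W_*=T^{2c_d+3},\quad \Lambda=2^{TW_*}.
\]
There are at most $\Lambda$ subsets of $\Omega$ of size at most $W_*$. Since $12c_d+37\leq4^{d+3}$, we have
\begin{equation}\label{eq:params}
\lambda_*\sqrt{W_*}\leq1,\qquad 4W_*\leq R,\qquad e^{-\lambda_*\sqrt{R/2}}\leq\Lambda^{-T^3}.
\end{equation}

\subsection{Operators Which Almost Commute}
Let $\HH$ be the span of the $\chi_A$ with $|A|\leq R$. For $B\in\mathcal G$ with $|B|\leq W_*$, let $M_B$ be multiplication by $\chi_B$ followed by orthogonal projection onto $\HH$. By associativity this is a self-adjoint contraction. For $P=\sum_B\widehat P(B)\chi_B$ we write $M_P=\sum_B\widehat P(B)M_B$.

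Let $K\chi_A=|A|\chi_A$ and $w_\mu=e^{\mu\sqrt K}$. We measure how far an operator moves the degree by the submultiplicative norm
\[
\norm X_\lambda=\sup_{|\mu|\leq\lambda}\norm{w_\mu Xw_{-\mu}}.
\]
For example $\norm{M_B}_\lambda\leq e^{\lambda\sqrt{|B|}}$. Functions of $K$ act on $\HH^m$ in each component, and on a tensor product with $\HH$ in the factor $\HH$.

The \emph{weight} of a polynomial is the sum of the absolute values of its coefficients. An invertible operator $Q$ on $\HH^m$, with $m\leq2^T$, is \emph{admissible} if $\norm{Q^{-1}}_{\lambda_*}\leq3$ and each block of $Q$ is a polynomial in the $M_B$ of degree at most 2 and weight at most $\Lambda^2$. The \emph{basic operators} are the $M_B$ and the blocks of inverses of admissible operators. They all satisfy $\norm\cdot_{\lambda_*}\leq3$. An \emph{expression of order $k$} is a noncommutative polynomial in basic operators of degree at most $k$ and weight at most $\Lambda^k$. Orders add under multiplication.

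\begin{lemma}[Commutation Lemma]\label{lem:commute}
If two expressions $X,Y$ of order $O(T^2)$ are equal as commutative polynomials, then $\norm{X\one-Y\one}\leq\Lambda^{-T^3/2}$.
\end{lemma}
\begin{proof}
Write $\norm X'=\norm{Xw_{-\lambda_*}}$. Then $\norm{YXY'}'\leq\norm Y\,\norm X'\,\norm{Y'}_{\lambda_*}$ and $\norm{X\one}\leq\norm X'$. The commutator $[M_B,M_{B'}]$ vanishes on degrees at most $R/2$, so $\norm{[M_B,M_{B'}]}'\leq2\Lambda^{-T^3}$ by \eqref{eq:params}. If $Q$ is admissible and $X$ acts on each component of $\HH^m$, then $[X,Q^{-1}]=-Q^{-1}[X,Q]Q^{-1}$. Therefore
\[
\norm{[X,Q^{-1}]}'\leq\Lambda^{O(1)}\max_B\norm{[X,M_B]}'.
\]
Apply this first with $X=M_{B'}$, and then with $X$ a block of another inverse. It follows that any two basic operators have $\norm{[X,X']}'\leq\Lambda^{O(1)-T^3}$. Now sort each monomial by adjacent transpositions. The total error is at most $\Lambda^{O(T^2)-T^3}$.
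\end{proof}

This error stays far below $2^{-T}$ even after multiplication by $\Lambda^{O(T^2)}$. We call such errors \emph{negligible}. We will freely reorder products of order $O(T^2)$ which are applied to $\one$.

\subsection{The Evaluation}
\begin{definition}[Event]
An $i$-event is a self-adjoint operator $E$ with $0\preceq E\preceq I$ such that $E$ and $I-E$ are both expressions of order $7T$, and both satisfy $\norm\cdot_{\lambda_i}\leq4$. Its \emph{defect} is $\norm{(E^2-E)\one}$.
\end{definition}

An $i$-event is also an $(i+1)$-event. If $E$ is an $i$-event then so is $I-E$, with the same defect. The next lemma supplies an event $N$ with the meaning ``none of $E_1,\dots,E_m$ occurs.''

\begin{lemma}[Disjunction Lemma]\label{lem:or}
Let $i\leq d$, $m\leq2^T$ and $\delta\geq2^{-T}$. Let $E_1,\dots,E_m$ be $i$-events of defect at most $\delta$. Then there is an $(i+1)$-event $N$ such that:
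\begin{enumerate}
\item $\norm{NE_j\one}=O(\sqrt\delta)$ for every $j$.
\item $\norm{X(I-N)\one}\leq2T\sum_j\norm{XE_j\one}+O(Tm\delta)$ for every contraction $X$ of order $O(T)$.
\end{enumerate}
\end{lemma}

Taking $X=N$ shows that $N$ has defect $O(Tm\sqrt\delta)$ when $\delta\leq1$. We postpone the proof to Section~\ref{sec:or} and first deduce the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\varphi_1,\dots,\varphi_k$ is a depth $d$ refutation of size $m<2^{\epsilon_dT}$. We assign an $i$-event $E_\varphi$ to each of its subformulas $\varphi$ of depth $i$.

For a variable or constant $y$ put $E_y=(I-M_{[y]})/2$, where $[0]=\one$ and $[1]=-\one$. This is a 0-event of defect 0. Put $E_{\neg\varphi}=I-E_\varphi$. If $\varphi$ begins with $\vee$, apply Lemma~\ref{lem:or} to the events of its disjuncts and put $E_\varphi=I-N$. In every case write $N_\varphi=I-E_\varphi$. For $1\leq j\leq k$, let $N_j$ be obtained by applying the lemma to $N_{\varphi_1},\dots,N_{\varphi_j}$. Thus $N_j$ means that the first $j$ lines are true. Put $N_0=I$.

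The defects at successive depths are bounded by $\delta_0=2^{-T}$ and $\delta_{i+1}=O(Tm\sqrt{\delta_i})$. Hence $\delta_i=O(T^2m^2\,2^{-T/2^i})$. Write $u\approx v$ if
\[
\norm{u-v}\leq(Tm)^{O(1)}2^{-T/2^{d+1}}.
\]
We use Lemma~\ref{lem:commute} throughout. In particular, a relation $X\one\approx Y\one$ persists when $X$ and $Y$ are multiplied on either side by a product of boundedly many events. Note that items 1 and 2 of Lemma~\ref{lem:or} also hold for $N_\varphi$ when $\varphi$ is its own only disjunct.

\emph{Binary disjunctions.} Let $\varphi=\psi\vee\psi'$. The disjuncts of $\varphi$ are those of $\psi$ together with those of $\psi'$. Item 1 for $\varphi$ and item 2 for $\psi$ give $N_\varphi(I-N_\psi)\one\approx0$, and the same holds for $\psi'$. Item 1 for $\psi,\psi'$ and item 2 for $\varphi$ give $N_\psi N_{\psi'}(I-N_\varphi)\one\approx0$. Together these yield
\begin{equation}\label{eq:binary}
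N_\varphi\one\approx N_\varphi N_\psi N_{\psi'}\one\approx N_\psi N_{\psi'}\one.
\end{equation}

\emph{Inferences.} Suppose that $\varphi$ is derived from $\psi_1,\dots,\psi_c$ by a rule of the system. Use \eqref{eq:binary} to expand $E_{\psi_1}\cdots E_{\psi_c}N_\varphi\one$ along the boundedly many connectives of the rule. We obtain a fixed polynomial in the events of the substituted formulas, applied to $\one$. Since the rule is sound, this polynomial vanishes on Boolean inputs. So it reduces to zero by boundedly many uses of $E^2\one\approx E\one$, and
\begin{equation}\label{eq:rule}
E_{\psi_1}\cdots E_{\psi_c}N_\varphi\one\approx0.
\end{equation}

\emph{Clauses.} Let $\varphi$ be a clause of the CNF, and let $y_1,\dots,y_h$ be the literals given by the $T$-solution. Since $T^2\leq R$, we have $N_{y_1}\cdots N_{y_h}\one=0$ exactly. Telescoping gives $\one=\sum_jN_{y_1}\cdots N_{y_{j-1}}E_{y_j}\one$. By item 1, $N_\varphi\one\approx0$.

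Now fix $j<k$. Item 1 gives $N_jN_{\varphi_h}\one\approx0$ for all $h\leq j$. The same holds for $h=j+1$. If $\varphi_{j+1}$ is a clause, this was just shown. Otherwise it has premises $\psi_1,\dots,\psi_c$ among the earlier lines. Then $N_j\one\approx N_jE_{\psi_1}\cdots E_{\psi_c}\one$, and we apply \eqref{eq:rule}. Item 2 for $N_{j+1}$, with $X=N_j$, now gives $N_j\one\approx N_jN_{j+1}\one$.

Since $N_j$ is a contraction, $\norm{N_{j+1}\one}$ is at least $\norm{N_j\one}$ minus the error in this relation. Starting from $\norm{N_0\one}=1$, we get $\norm{N_k\one}\geq1/2$ if $\epsilon_d$ is small enough. But $\varphi_k=0$, so $N_{\varphi_k}=I$, and item 1 gives $N_k\one\approx0$. This is a contradiction.
\end{proof}

\section{Proof of the Disjunction Lemma}\label{sec:or}
We first explain the construction as though the cube had points. Replace each $E_j$ by a low degree polynomial $P_j$. At a point $x$, list the values of $P_j$ and of its derivatives of all orders in one long vector, scaling order $k$ by $\kappa^k$. Let $S(x)$ measure how well linear combinations of these vectors approximate the vector $(1,0,0,\dots)$. If every $P_j(x)$ is zero, then $S(x)=0$. If some $P_j(x)$ is 1 and its derivatives are not too large, then $S(x)\geq1/3$. So a high power of $1-S$ should serve as $N$.

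Two facts are needed. The locality lemma says that $S$ barely moves the degree, however many polynomials there are. The gradient lemma says that the derivatives of an event are too large only on an exponentially small set.

Write $\lambda=\lambda_i$, and put
\[
W=(2T/\lambda)^2\leq W_*,\qquad \kappa=\lambda^4/T^9.
\]
Then $\lambda_{i+1}=\kappa/T^2$. Let $P_j$ be the part of $E_j\one$ of degree at most $W$. Since $\norm{w_\lambda E_j\one}\leq4$, we have
\begin{equation}\label{eq:trunc}
\norm{P_j}\leq1,\qquad\norm{E_j\one-P_j}\leq4e^{-2T}.
\end{equation}

For $B\subseteq\Omega$ let $\zeta(B)=(|B|,1_B)\in\mathbb R\oplus\mathbb R^\Omega$, where $1_B$ is the real indicator vector of $B$. Then $\norm{\zeta(B)}\leq2|B|$. Let $\mathcal F=\bigoplus_{k\geq0}(\mathbb R\oplus\mathbb R^\Omega)^{\otimes k}$, and let $e$ be the unit vector spanning its summand $k=0$. For $|B|\leq W$ put
\[
\xi_B=\bigoplus_{k\geq0}\bigl(\kappa\zeta(B)\bigr)^{\otimes k}\in\mathcal F.
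\]
Here $\kappa\norm{\zeta(B)}\leq1/2$, so $\norm{\xi_B}^2\leq4/3$. Define maps from $\HH^m$ and from $\HH$ into $(\HH\otimes\mathcal F)\oplus\HH^m$ by
\[
F(u_1,\dots,u_m)=\Bigl(\sum_j\sum_B\widehat{P_j}(B)\,M_Bu_j\otimes\xi_B,\ (u_1,\dots,u_m)\Bigr),\qquad
\iota u=(u\otimes e,\,0).
\]
Finally put
\[
Q=F^*F\succeq I,\qquad\Pi=FQ^{-1}F^*,\qquad S=\iota^*\Pi\iota,\qquad N=(I-S)^{2T}.
\]
The operator $\Pi$ is the orthogonal projection onto the range of $F$, so $0\preceq S\preceq I$. Explicitly,
\begin{equation}\label{eq:explicit}
Q_{jj'}=1_{j=j'}I+\sum_{B,B'}\widehat{P_j}(B)\widehat{P_{j'}}(B')\ip{\xi_B}{\xi_{B'}}M_BM_{B'},\qquad
S=\sum_{j,j'}M_{P_j}(Q^{-1})_{jj'}M_{P_{j'}}.
\end{equation}

\subsection{The Projection Is Local}
\begin{lemma}[Locality Lemma]\label{lem:local}
The operator $Q$ is admissible, and $N$ is an $(i+1)$-event.
\end{lemma}
\begin{proof}
The point is that reweighting the degrees before applying $F$ has the same effect as applying an operator close to the identity afterwards.

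For $A\in\mathcal G$ let $\eta(A)=(1,-2\cdot1_A)$, so that $\ip{\eta(A)}{\zeta(B)}=|A+B|-|A|$. Let $D_A$ be the operator on $\mathcal F$ which kills $e$ and otherwise contracts the first tensor factor with $\eta(A)/\kappa$. Then
\[
D_A\xi_B=(|A+B|-|A|)\,\xi_B,\qquad\norm{D_A}\leq\sqrt{1+4|A|}\big/\kappa.
\]
Let $y_0=16/\kappa^2$ and $\theta(y)=\sqrt{y+y_0}$. We have $\norm{D_A}\leq2\theta(|A|)/\kappa\leq\theta(|A|)^2/2$. So $\theta(|A|+D_A)$ is defined by the binomial series. Using $1-\sqrt{1-z}\leq z$ to sum that series, we get
\[
\norm{\theta(|A|+D_A)-\theta(|A|)I}\leq\norm{D_A}/\theta(|A|)\leq2/\kappa.
\]

Fix $|\mu|\leq\lambda_{i+1}$, and put $g=e^{\mu\theta(K)}$. Let $Y_\mu$ act on $\chi_A\otimes\mathcal F$ by $\exp\bigl(\mu(\theta(|A|+D_A)-\theta(|A|))\bigr)$, and let it act as the identity on $\HH^m$. Then $\norm{Y_{\pm\mu}-I}\leq\epsilon:=1/(20T)$. A term $\chi_A\otimes\xi_B$ in the output of $F$ arises only from the input monomial $\chi_{A+B}$. Conjugation by $g$ multiplies this term by $e^{\mu(\theta(|A+B|)-\theta(|A|))}$, which is its eigenvalue under $Y_\mu$. Hence
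\[
g^{-1}Fg=Y_\mu F,\qquad g^{-1}F^*g=F^*Y_{-\mu}^*.
\]

Write $F=UQ^{1/2}$ with $U$ an isometry, and put $Y=U^*Y_{-\mu}^*Y_\mu U$. Then $\norm{Y-I}\leq3\epsilon$ and $g^{-1}Qg=Q^{1/2}YQ^{1/2}$. Therefore
\[
g^{-1}Q^{-1}g=Q^{-1/2}Y^{-1}Q^{-1/2},\qquad g^{-1}\Pi g=Y_\mu UY^{-1}U^*Y_{-\mu}^*.
\]
The first operator has norm at most 2. The second differs from $UU^*=\Pi$ by at most $(1+\epsilon)^2/(1-3\epsilon)-1\leq10\epsilon$. Thus $\norm{g^{-1}(I-S)g}\leq1+1/(2T)$, and so $\norm{g^{-1}Ng}\leq\exp(1)$.

Since $0\leq\theta(y)-\sqrt y\leq4/\kappa$, replacing $g$ by $w_\mu$ costs a factor of at most $e^{4/T^2}$. We conclude that $\norm{Q^{-1}}_{\lambda_{i+1}}\leq3$ and $\norm N_{\lambda_{i+1}}\leq3$.

Each $P_j$ has weight at most $\sqrt\Lambda$ by \eqref{eq:trunc}. So \eqref{eq:explicit} shows that $Q$ is admissible and that $I-S$ has order 3. Hence $N$ and $I-N$ have order $7T$.
\end{proof}

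\subsection{Events Have Small Derivatives Almost Everywhere}
\begin{lemma}[Gradient Lemma]\label{lem:gradient}
Let $E$ be an $i$-event, and let $P$ be the part of $E\one$ of degree at most $W$. If $X$ is a contraction of order $O(T)$, then
\[
\Bigl\Vert\sum_B\widehat P(B)\,M_BX\one\otimes\xi_B\Bigr\Vert^2\leq2\norm{X\one}^2+O(2^{-T}).
\]
\end{lemma}

The additive error is the essential feature. The bound remains informative when $X$ describes a set of exponentially small measure.

\begin{proof}
We will use the elementary inequality
\begin{equation}\label{eq:poly}
(1+y)^k\leq(4k/\eta)^{2k}e^{\eta\sqrt y/2}\qquad(y\geq0,\ k\geq1,\ 0<\eta\leq1).
\end{equation}

\emph{Derivatives as expressions.} For $z\in\Omega$, let $Z_z$ negate the monomials $\chi_A$ with $z\in A$ and fix the others. It commutes with $K$, and $Z_zM_BZ_z=\pm M_B$. So conjugation by $Z_z$ preserves admissibility and the order of an expression. For an operator $Y$ put
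\[
\nabla_zY=(Y-Z_zYZ_z)/2,\qquad\nabla_0Y=\sum_{z\in\Omega}\nabla_zY.
\]
These operations multiply the matrix entry $Y(A,A')$ by the corresponding coordinate of $\zeta(A+A')$.

For a word $\omega$ of length $k\leq T$ over $\{0\}\cup\Omega$, let $\nabla_\omega E$ be the iterated derivative. It is a self-adjoint expression of order $O(T)$. Let $\Delta_k$ be the column of all $\nabla_\omega E$ with $|\omega|=k$. Its matrix entries are $E(A,A')\,\zeta(A+A')^{\otimes k}$. Put
\[
\Gamma=\sum_{k=1}^T\kappa^{2k}\Delta_k^*\Delta_k=\sum_{1\leq|\omega|\leq T}\kappa^{2|\omega|}(\nabla_\omega E)^2.
\]
This is also an expression of order $O(T)$.

\emph{A moment bound.} We claim that $\norm{\Gamma^T\one}\leq2^{-T}$. The identities
\[
|A+A'|=|A|+|A'|-2\ip{1_A}{1_{A'}},\qquad 1_{A+A'}=1_A+1_{A'}-2\cdot1_{A\cap A'}
\]
give a factorization $\zeta(A+A')=\beta(A)v(A')$. Here $v(A')=(1,\zeta(A'))$ has norm at most $1+|A'|$, and $\beta(A)$ is a linear map of norm at most $3(1+|A|)$. So $\Delta_k$ is the composition of three maps:
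\[
\chi_{A'}\mapsto\chi_{A'}\otimes v(A')^{\otimes k},\qquad E\otimes I,\qquad\chi_A\otimes y\mapsto\chi_A\otimes\beta(A)^{\otimes k}y.
\]
The first and last of these commute with functions of $K$.

Let $\eta=\lambda/(2T)$, and suppose that $[\mu-\eta,\mu]\subseteq[-\lambda,\lambda]$. Apply $\norm E_\lambda\leq4$ at the weight $\mu-\eta/2$, and apply \eqref{eq:poly} to each of the two outer maps. For $1\leq k\leq T$ this gives
\[
\norm{w_{\mu-\eta}\Delta_kw_{-\mu}}\leq4\cdot3^k(4k/\eta)^{4k}\leq(8T/\eta)^{4k}.
\]
The condition on $\mu$ is preserved by $\mu\mapsto\eta-\mu$. Taking adjoints therefore gives the same bound for $\Delta_k^*$. Now $\kappa(8T/\eta)^4=16^4/T\leq1/2$, so
\[
\norm{w_{\mu-2\eta}\Gamma w_{-\mu}}\leq\sum_{k\geq1}4^{-k}\leq\tfrac12\qquad(2\eta\leq\mu\leq\lambda).
\]
Applying this $T$ times, starting from $\mu=\lambda$ and $w_\lambda\one=\one$, proves the claim.

\emph{Conclusion.} For $u\in\HH$ put $J_k(u)=\sum_A\widehat u(A)\,\chi_A\otimes(\kappa\zeta(A))^{\otimes k}$. Commuting $X$ with each $M_B$ shows that the vector in the statement is $(X\otimes I)\bigoplus_kJ_k(P)$, up to a negligible error.

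The summands with $k>T$ have total norm $O(2^{-T})$, because $\norm{J_k(P)}\leq2^{-k}$. For $k\leq T$, inequality \eqref{eq:poly} with $\eta=\lambda$ gives $\norm{\kappa\zeta(A)}^k\leq2^{-k}e^{\lambda\sqrt{|A|}/2}$. Hence
\[
\sum_{k\leq T}\norm{J_k(E\one-P)}^2\leq\tfrac43\,e^{-\lambda\sqrt W}\norm{w_\lambda E\one}^2=O(e^{-2T}).
\]
So, with error $O(2^{-T})$, we may replace $\bigoplus_kJ_k(P)$ by $\bigoplus_{k\leq T}J_k(E\one)=\bigoplus_{k\leq T}\kappa^k\Delta_k\one$, where $\Delta_0=E$. All of these vectors have norm $O(1)$.

After commuting $X$ to the right, the squared norm we must bound is
\[
\norm{EX\one}^2+\ip{X\one}{\Gamma X\one}+O(2^{-T}).
\]
The first term is at most $\norm{X\one}^2$. Since $y\leq1+y^{2T}$ for all real $y$, the spectral theorem bounds the second by $\norm{X\one}^2+\norm{\Gamma^TX\one}^2$. Finally, $\Gamma^TX\one$ differs negligibly from $X\Gamma^T\one$, which has norm at most $2^{-T}$.
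\end{proof}

\subsection{Completing the Proof}
\begin{proof}[Proof of Lemma~\ref{lem:or}]
By Lemma~\ref{lem:local}, $N$ is an $(i+1)$-event.

For item 1, fix $j$ and $k<2T$. Put $X=(I-S)^kE_j$ and $u=X\one$. Up to a negligible error, $M_{P_j}u$ equals $XP_j$. By \eqref{eq:trunc} this is within $O(2^{-T})$ of $(I-S)^kE_j^2\one$, which is within $\delta$ of $u$. Hence
\[
\ip u{M_{P_j}u}\geq\norm u^2-O(\delta).
\]
Let $v$ be the image under $F$ of the tuple which has $u/3$ in position $j$ and zero elsewhere. Then $\ip{\iota u}v=\frac13\ip u{M_{P_j}u}$. By the gradient lemma, $\norm v^2\leq\frac19\bigl(\norm u^2+2\norm u^2\bigr)+O(\delta)$. Since $v$ lies in the range of $\Pi$,
\[
\ip u{Su}=\norm{\Pi\iota u}^2\geq2\ip{\iota u}v-\norm v^2\geq\tfrac13\norm u^2-O(\delta).
\]
It follows that $\norm{(I-S)u}^2\leq\ip u{(I-S)u}\leq\frac23\norm u^2+O(\delta)$. Iterating over $k=0,\dots,2T-1$ gives
\[
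\norm{NE_j\one}^2\leq(2/3)^{2T}+O(\delta)=O(\delta).
\]

For item 2, write $I-N=\sum_{k<2T}(I-S)^kS$ and $S=\sum_jO_jM_{P_j}$, where $O_j$ is the $j$th block of $\iota^*FQ^{-1}$. Each $O_j$ is an expression of bounded order. It is a contraction because $\norm{FQ^{-1}}=\norm{Q^{-1/2}}\leq1$. Up to a negligible error,
\[
X(I-N)\one=\sum_{k<2T}\sum_j(I-S)^kO_j\,XP_j.
\]
The right side has norm at most $2T\sum_j\norm{XP_j}$, and \eqref{eq:trunc} finishes the proof.
\end{proof}

\end{document}
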